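\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{comm}{Comments}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Tr}{\operatorname{Tr}}

\title[The Space Overhead of Quantum Fault Tolerance]{The Space Overhead of Quantum Fault Tolerance Is $1+\Theta(p\log^2(1/p))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a constant factor, the redundancy that a quantum memory needs when error correction is itself noisy. We consider circuits of two-qubit gates and single-qubit measurements, under noiseless classical control, in which every qubit is depolarized with a small probability $p$ at every step. We show that $k$ logical qubits can be stored on $(1+O(p\log^2(1/p)))k$ physical qubits, plus a polylogarithmic number. The same space supports universal computation with polylogarithmic slowdown. We also prove that every memory, whatever its code and decoder, needs $(1+\Omega(p\log^2(1/p)))k$ qubits. The capacity of the depolarizing channel calls for a redundancy of only $\Theta(p\log(1/p))$, so fault tolerance costs exactly one more logarithmic factor than communication.
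\end{abstract}

\maketitle

\section{Introduction}

Quantum low-density parity-check (QLDPC) codes can now match the rates of random codes. Pfister, Sprumont and Z\'emor \cite{PSZ26} construct quantum Tanner codes that approach the capacity of the erasure channel and are decoded in linear time. Mittal, Srivastava, Tulsiani and Wootters \cite{MSTW26} give QLDPC codes that approach the hashing bound of memoryless Pauli channels. In both works the noise acts once, and the syndrome is then handed to the decoder.

The main reason to want sparse checks is that a real syndrome has to be extracted by a circuit. That circuit takes time, occupies qubits, and suffers from the noise it is meant to remove. This raises the question behind the search for capacity-achieving QLDPC codes: how close to capacity can one store quantum information when all of these costs are counted?

Let $p$ be the noise rate per qubit and per step, and suppose that $k$ logical qubits occupy $(1+\eta)k$ physical qubits, ancillas included. Capacity gives the lower bound $\eta=\Omega(p\log(1/p))$ \cite{FMS22}. Constant-overhead fault tolerance shows that $\eta$ can tend to $0$ with $p$ \cite{Got14,FGL18}. To our knowledge, the order of the optimal $\eta$ was unknown, and so was the exponent of $p$.

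There is a natural reason to expect a large gap. If checks are measured by coupling ancillas to the data qubits, then with $\eta k$ ancillas a typical data qubit is visited once in about $1/\eta$ steps. It accumulates an error probability $p/\eta$ in the meantime, which suggests $\eta\gtrsim\sqrt p$. We avoid this obstacle by computing the checks in place, on the data qubits themselves, in logarithmic depth. A single fault can then damage half of a block, and most of our work goes into a code that tolerates this. We also prove that the logarithmic delay cannot be avoided and that it must be paid for in redundancy.

\medskip
\noindent\textbf{Results}

\noindent The model is defined in Section~\ref{sec:model}. There are absolute constants $c,C,p_0>0$ such that the following hold for all $0<p\le p_0$.

\begin{theorem}\label{thm:upper}
Let $k,T\ge1$ and $0<\delta\le1/2$, and put $\Lambda=(p^{-1}\log(kT/\delta))^C$. There is a memory that stores $k$ qubits for $T$ steps with error at most $\delta$ on
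\[
N\le\big(1+Cp\log^2(1/p)\big)k+\Lambda
\]
qubits. Moreover, consider any depth-$T$ circuit of Hadamard, CNOT and $\pi/8$ gates on $k$ qubits, with input $|0^k\rangle$ and a final measurement in the computational basis. Its output can be sampled within total variation distance $\delta$ by a noisy circuit with the same bound on $N$ and at most $\Lambda T$ steps.
\end{theorem}

\begin{theorem}\label{thm:lower}
Every memory on $N$ qubits that stores $k$ qubits for $T\ge\log(1/p)$ steps with error at most $\delta$ satisfies
\[
(1-4\delta)k\le\big(1-cp\log^2(1/p)\big)N+3 .
\]
\end{theorem}

Define the \emph{memory capacity} $M(p)$ as the supremum of the rates $R$ such that, for every $T$ and every $\delta>0$, there are memories with $k/N\ge R$ and arbitrarily large $k$. The two theorems give the following.

\begin{corollary}
As $p\to0$, we have $1-M(p)=\Theta(p\log^2(1/p))$.
\end{corollary}

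For fixed $p$, the term $\Lambda$ remains $o(k)$ when $T$ and $1/\delta$ are as large as $2^{k^{1/(2C)}}$. The rate of Theorem~\ref{thm:upper} is therefore sustained for a stretched-exponential time. By Theorem~\ref{thm:lower}, its order cannot be improved even if only $\log(1/p)$ steps are required.

\part{Overview}

\section{Noisy circuits and quantum memories}\label{sec:model}

A \emph{noisy circuit} acts on $N$ qubits in discrete steps. At each step a classical controller, which knows all earlier measurement outcomes, applies operations to disjoint sets of qubits. An operation is either
\begin{itemize}
\item an arbitrary unitary on one or two qubits, or
\item a measurement of one qubit in the computational basis, which leaves that qubit reset to $|0\rangle$.
\end{itemize}
Then every qubit, used or idle, independently suffers each of $X,Y,Z$ with probability $p/3$. We call a pair (qubit, step) a \emph{site}, and a Pauli error at a site a \emph{fault}.

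Any two qubits may interact. As in \cite{Got14,FMS22}, classical computation is noiseless and takes no time. The number $N$ includes every ancilla.

A \emph{memory} for $k$ qubits consists of an ideal encoder, $T$ steps of a noisy circuit, and an ideal decoder. The encoder may pass classical data to the controller, and the decoder sees everything that the controller knows. The memory has \emph{error at most $\delta$} if the resulting channel has entanglement fidelity at least $1-\delta$. The computation in Theorem~\ref{thm:upper} uses no ideal encoder or decoder.

\section{Comparison with Prior Work}

Gottesman \cite{Got14} showed that suitable QLDPC codes give fault tolerance with constant space overhead. Fawzi, Grospellier and Leverrier \cite{FGL18} realised this with quantum expander codes, for any overhead above $1$ and noise below a threshold that depends on the overhead. Later schemes \cite{YK24,NP25} reduce the time overhead and also account for classical processing time, which we do not. These works do not determine how the best overhead depends on $p$. Christandl and M\"uller-Hermes \cite{CM24} study communication with noisy encoders and decoders, where the redundancy is measured in channel uses and workspace is not counted.

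Fawzi, M\"uller-Hermes and Shayeghi \cite{FMS22} proved that the overhead is at least the inverse of the quantum capacity of the noise, even if gates act on arbitrarily many qubits. They also showed that the number of qubits must grow at least logarithmically with $T$, so some additive term is needed in Theorem~\ref{thm:upper}. The depolarizing channel has capacity $1-\Theta(p\log(1/p))$; see \cite{LLS18}. For two-qubit gates, Theorem~\ref{thm:lower} thus improves their bound on the redundancy by an unbounded factor.

Our construction uses several existing ideas. As in \cite{BZ02,PSZ26}, an inner code of fixed length carries almost all the redundancy, and an outer code of rate close to $1$ removes what remains. Folding a check onto a data qubit and unfolding it appears in \cite{MBG23}. The errors that spread during a check are the hook errors of \cite{DKLP02}, and keeping a residual error under control from one noisy syndrome is the single-shot principle of \cite{Bom15}. Following a good code by small independent random maps is a hashing technique from \cite{IKOS08}. The outer levels combine Knill's teleportation \cite{Kni05} with a concatenation of growing high-rate codes in the manner of \cite{YK24}. The new ingredients are the lower bound of Section~\ref{sec:lower} and the inner code of Section~\ref{sec:inner}.

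\section{Where the two logarithms come from}

This section is informal. Write $L=\log(1/p)$.

\subsection{Faults have to wait}
A measured qubit holds no quantum information, so a memory with redundancy $\eta$ measures at most about $\eta N$ qubits per step. Over a small multiple of $\log(1/\eta)$ steps, the backward light cones of these measurements miss most sites. At any moment, therefore, about $pNL$ recent faults have had no effect on any measurement. Each has about $L$ bits of entropy, and the redundancy must accommodate all of it. The proof has to rule out that degeneracy makes this entropy harmless. We do so by revealing enough about the faults to leave a dephasing channel, whose capacity is known.

\subsection{Measuring checks in place}
To match this bound, we need blocks of about $1/p$ qubits with $O(L^2)$ checks, all measured in depth $O(L)$. A block then suffers $O(L)$ faults per round. We group the qubits into qudits of $\ell=\Theta(L)$ qubits and use $O(\ell)$ checks over $\F_{2^\ell}$. A fixed change of basis places $\ell$ checks at a time on disjoint sets of qudits. There they are computed in parallel, by one layer of multiplications and a tree of additions.

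A fault in a tree applies part of a check to the data. Such an error can have very large weight, but it is described by $O(\ell)$ bits. It also depends only on the checks of one type, while it is detected by the checks of the other type. A union bound over descriptions shows that random checks handle $\Omega(\ell)$ faults per round.

\subsection{Extending the lifetime}
An inner block fails with probability at most a large power of $p$ per round. The outer levels can therefore be corrected so rarely that their ancillas, however numerous for each correction, take negligible space on average.

\part{Proofs}

\section{Notation and Conventions}

Logarithms are in base $2$, $L=\log(1/p)$, and $[n]=\{1,\dots,n\}$. Implied constants are absolute, and $p$ is smaller than a suitable absolute constant. Entropy is denoted by $H$, and $I(R\rangle Q)=H(Q)-H(RQ)$ is the coherent information. It is convex in the state and does not increase under channels on $Q$.

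We use four known results. First, every invertible binary $\ell\times\ell$ matrix is implemented in place by a CNOT circuit of depth $O(\ell)$ \cite{KMS07}.

Second, a narrow-sense binary BCH code of length $m=2^u-1$ and designed distance $2s+1\le2^{\lceil u/2\rceil}-1$ contains its dual \cite{Ste99}. It gives a CSS code that encodes at least $m-2su$ qubits and corrects $s$ errors.

Third, arbitrary states can be prepared with $O(p)$ noise. One runs the preparation inside a concatenated code and then removes the levels of concatenation one at a time.

\begin{theorem}[\cite{Got14}; see also \cite{FGL18,CFG24}]\label{thm:prep}
There is a constant $c_0$ such that the following holds for all small enough $p$. Let $\psi$ be an $m$-qubit state prepared by $s$ Hadamard, CNOT and $\pi/8$ gates, and let $0<\xi\le1/4$. There is a noisy circuit, using at most $((s+m)\log(1/\xi))^{c_0}$ qubits and steps, whose output is as follows outside an event of probability at most $\xi$. It is $\psi$ with an arbitrary error on a random set of qubits, and this set contains any $r$ given qubits with probability at most $(c_0p)^r$.
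\end{theorem}

We call this circuit a \emph{factory}. We always take $\xi=p^m$ and regard the exceptional event as an error on all $m$ qubits. Any $r$ given output qubits are then faulty with probability at most $(p')^r$, where $p'=(c_0+1)p$.

Fourth, we use error correction by teleportation \cite{Kni05}. Take a data block of a CSS code, and two further blocks in the encoded maximally entangled state. A transversal Bell measurement of the data and the first of these blocks reveals the syndrome of the product $e$ of their Pauli errors. Suppose that a decoder infers an error $\hat e$ with this syndrome. After a Pauli correction, the second block holds the logical state of the data, altered by the logical class of $e\hat e$, and carries only its own physical errors. We call this a \emph{refresh}. It takes $O(1)$ steps, and a fault in the Bell measurement is equivalent to a single-qubit error on the data.

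\section{Recent Faults Must Be Stored}\label{sec:lower}

We begin with the standard capacity bound for dephasing channels \cite{DS05}, and include a short proof.

\begin{lemma}\label{lem:dephase}
Let $\pi$ be a distribution on $\F_2^N$. Apply $Z^z$, with $z\sim\pi$, to the $N$-qubit system $Q$ of any state on $RQ$. The resulting state satisfies $I(R\rangle Q)\le N-H(\pi)$.
\end{lemma}

\begin{proof}
By convexity we may assume that the input is pure. Let $P$ be the distribution of a computational basis measurement of $Q$, so that $H(Q)\le H(P)$. Put $\varphi_x=\sum_z\sqrt{\pi(z)}(-1)^{x\cdot z}|z\rangle$ and $\sigma_a=\sum_xP(x)|\varphi_{x+a}\rangle\langle\varphi_{x+a}|$. The state of the environment is $\sigma_0$, so $H(RQ)=H(\sigma_0)$.

The states $\sigma_a$ are unitarily equivalent, and their average over a uniform $a$ is $\operatorname{diag}(\pi)$. Their Holevo information about $a$ is thus $H(\pi)-H(\sigma_0)$. By data processing it is at most $I(a;x+a)=N-H(P)$, where $x\sim P$. Hence $H(P)-H(\sigma_0)\le N-H(\pi)$.
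\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Feed the memory with half of a maximally entangled state, whose other half is $R$. The decoded state on $RQ'$ satisfies $H(RQ')\le1+2k\delta$ by Fano's inequality, and $H(Q')\ge k-H(RQ')$. Let $Q$ be the $N$ physical qubits and let $M$ be the classical record of the controller. By data processing, at every moment we have
\begin{equation}\label{eq:coherent}
I(R\rangle QM)\ge k':=(1-4\delta)k-2 .
\end{equation}
In particular $k'\le N$. The theorem follows at once if $N\le1/(pL^2)$ or $k'\le(1-\sqrt p)N$, so we assume that neither holds. Put
\[
D=\lfloor L/8\rfloor,\qquad \Delta=4^D\le p^{-1/4},\qquad g=\lfloor p^{-1/4}\rfloor .
\]
We consider only the first $D$ steps.

\emph{Most sites are not observed.} Just after the operations of a step, each measured qubit is pure. So $I(R\rangle QM)\le H(Q|M)$ is at most $N$ minus the expected number of measurements in that step. By \eqref{eq:coherent}, this expected number is at most $\sqrt pN$.

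Fix the value $m$ of the record after step $D$. It determines all the operations so far. Call a site \emph{free} if its forward light cone, up to step $D$, meets no measurement. Each measurement lies in the forward cone of fewer than $2^D$ sites. The expected number of non-free sites is therefore at most $D2^D\sqrt pN\le p^{3/8}DN$.

Let $K_m(F)$ be the product of the gates, the measurement operators and the faults $F$. The forward cone of a free site contains only unitary gates and free sites. We can thus move the faults at free sites to the end, starting with the latest, and obtain
\begin{equation}\label{eq:factor}
K_m(F)=W\,K_m(F_{\text{non-free}}),\qquad W=\prod_{s\text{ free}}V_sF_sV_s^\dagger .
\end{equation}
Here the product is ordered by time, $F_s$ is the Pauli operator at $s$, and $V_s$ is the product of the gates in the cone of $s$. Since $W$ is unitary, the likelihood of $m$ does not depend on the free faults. Conditioned on $m$, they keep their original independent distribution and are independent of the other faults. The conditional state of $RQ$ is $\E[W\sigma_mW^\dagger]$ for some state $\sigma_m$.

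\emph{Grouping the free sites.} Say that two free sites \emph{conflict} if their cones share a qubit at step $D$. A cone ends in at most $2^D$ qubits, and a qubit lies in the cones of fewer than $2^D$ sites. So each site conflicts with at most $\Delta$ sites, itself included.

Greedily form disjoint \emph{full groups} of $g$ pairwise non-conflicting free sites. This is possible as long as $g\Delta$ sites remain, and we make each leftover site a group by itself. Since $g\Delta\le p^{-1/2}$ and $N>1/(pL^2)$, the expected number of sites in full groups is at least $DN/2$. Two groups conflict if they contain conflicting sites.

Call a full group \emph{selected} if it contains exactly one fault, that fault is $Z$, and every other group that conflicts with it is free of faults. At most $g\Delta$ groups conflict with a given one. Given $m$, a full group is therefore selected with probability at least
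\[
\frac{gp}{3}(1-p)^{g+g^2\Delta}\ge\frac{gp}{6}.
\]
The number $S$ of selected groups thus satisfies $\E S\ge pDN/12$.

\emph{Reduction to dephasing.} Reveal to the decoder which groups are selected, together with the faults in all other groups. This can only increase the coherent information. Moving the fault of a selected group to another site of that group changes neither the revealed data nor the probability. Given the revealed data, the positions of the faults in the selected groups are thus independent and uniform.

The operators $V_sZ_sV_s^\dagger$, for all sites $s$ of all selected groups, have pairwise disjoint supports. These supports are also disjoint from those of the other nontrivial factors in \eqref{eq:factor}, which are now known. After a unitary change of basis, the operators are $Z$ operators on distinct qubits. The conditional state is therefore the output of a dephasing channel with $H(\pi)=S\log g$. Lemma~\ref{lem:dephase} and \eqref{eq:coherent} give
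\[
k'\le N-\E[S]\log g\le N-\frac{pDN\log g}{12}\le(1-cpL^2)N.\qedhere
\]
\end{proof}

\section{A Code Whose Checks Are Measured in Place}\label{sec:inner}

Throughout this section $\ell$ is a sufficiently large multiple of $500$, and
\[
t=\ell/500,\qquad q=2^\ell,\qquad 4\ell^2\le n\le q^{1/3}.
\]
We prove the following statement.

\begin{proposition}\label{prop:inner}
There is a CSS code with parameters $[[n\ell^2,(n-4)\ell^2]]$, a correction circuit called a \emph{round}, and a decoder with the following properties. A round uses $\ell^2$ ancillas and $O(\ell)$ steps. Start from a code state and run any number of rounds, each with at most $t$ faults. Then the decoder, given the exact syndrome of the final error, finds that error up to a stabilizer. Single-qubit errors just before or after a round may be counted among its faults.
\end{proposition}

\subsection{The code}
Identify $\F_q$ with $\F_2^\ell$ through a self-dual basis, so that the binary inner product is $\Tr(xy)$. A \emph{qudit} is a set of $\ell$ qubits, with Pauli operators
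\[
X^\lambda|x\rangle=|x+\lambda\rangle,\qquad Z^\lambda|x\rangle=(-1)^{\Tr(\lambda x)}|x\rangle\qquad(\lambda\in\F_q).
\]
Adding one qudit into another takes one step. Multiplying a qudit by a nonzero constant takes $O(\ell)$ steps. Hadamard gates on all $\ell$ qubits exchange $X^\lambda$ and $Z^\lambda$.

A block consists of $n$ \emph{cells} of $\ell$ qudits each. An error of one type is a vector $x\in\F_q^n\otimes\F_q^\ell$, and $x_i\in\F_q^\ell$ is its restriction to cell $i$.

Fix an invertible binary $\ell\times\ell$ matrix $G$ such that $|v|+|Gv|>\ell/10$ for all nonzero $v\in\F_2^\ell$. A random invertible matrix fails with probability at most $2^{2h(1/10)\ell}/(2^\ell-1)<1$, where $h$ is the binary entropy function. The same inequality then holds for nonzero $v\in\F_q^\ell$, as one sees by applying a suitable $\F_2$-linear functional to each coordinate. Let $g_1,\dots,g_\ell$ be the rows of the identity matrix and $g_{\ell+1},\dots,g_{2\ell}$ the rows of $G$. Thus
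\begin{equation}\label{eq:spread}
\#\{j:g_j\cdot v\ne0\}>\ell/10\qquad\text{for all }0\ne v\in\F_q^\ell .
\end{equation}
The $j$th \emph{slice} of $x$ is $x^{(j)}=(g_j\cdot x_i)_{i\in[n]}\in\F_q^n$.

Let $A=(a_1,\dots,a_{2\ell})$ and $B=(b_1,\dots,b_{2\ell})$ be two linearly independent tuples in $\F_q^n$ with $a_j\cdot b_{j'}=0$ for all $j,j'$. We choose them in Lemma~\ref{lem:choice}. The $Z$-checks are the vectors $a_j\otimes g_j$ and the $X$-checks are the vectors $b_j\otimes g_j$. Their $\F_q$-spans are orthogonal and each has dimension $2\ell$, so they define a CSS code with the stated parameters.

The $j$th syndrome symbol of an $X$-error $x$ is $a_j\cdot x^{(j)}$. We write $\cS$ for the span of the $X$-checks.

\subsection{The round and its faults}
A round has four \emph{stages}. They measure the $Z$-checks with $j\le\ell$, the $Z$-checks with $j>\ell$, and then the two halves of the $X$-checks. The round ends with a Pauli correction. A stage for $Z$-checks proceeds as follows.
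\begin{enumerate}
\item In every cell, apply the identity (first half) or $G$ (second half), by a fixed circuit of qudit additions. For each $j$ in the current half, one qudit of cell $i$ now holds $x^{(j)}_i$.
\item Multiply this qudit by the $i$th coordinate of $a_j$, if that coordinate is nonzero.
\item For each $j$, list these multiplied qudits in order of increasing $i$ and number them from $0$. For $s=0,1,\dots$, add number $r+2^s$, when it exists, into number $r$, for all $r$ divisible by $2^{s+1}$.
\item Qudit number $0$ now holds $a_j\cdot x^{(j)}$. Add it into a fresh ancilla qudit and measure the ancilla.
\item Run (3), (2) and (1) backwards.
\end{enumerate}
The $\ell$ checks of a stage use disjoint qudits in (2)--(4), so a stage takes $O(\ell+\log n)=O(\ell)$ steps. A stage for $X$-checks is the same circuit with $b_j$ in place of $a_j$, between two layers of Hadamard gates on the data.

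Each initial segment of the circuit in (1) applies an invertible binary matrix to a cell. Let $\Gamma$ consist of the rows of these matrices and the columns of their inverses. It has $O(\ell^2)$ elements, includes the unit vectors, and does not depend on $A$ or $B$. For $\lambda\in\F_q$ we define:
\begin{itemize}
\item a \emph{local error} is a vector equal to $\lambda v$, with $v\in\Gamma$, on one cell and to zero elsewhere;
\item an \emph{$X$-hook} is a vector $\lambda(b_j|_I)\otimes g_j$, where $I\subseteq[n]$ is an interval and $b_j|_I$ is set to zero outside $I$;
\item a \emph{$Z$-hook} is defined in the same way with $a_j$.
\end{itemize}
There are at most $q(n|\Gamma|+2\ell n^2)\le q^2$ local errors and hooks of a given type.

\begin{lemma}\label{lem:faults}
A stage for $Z$-checks with faults is equivalent to a Pauli error, followed by the ideal measurement with some symbols misreported, followed by another Pauli error. Each fault contributes at most two local errors to the $X$-part, at most one local error or $Z$-hook to the $Z$-part, and at most one misreported symbol. The same holds for $X$-checks with $X$ and $Z$ exchanged.
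\end{lemma}

\begin{proof}
Move a fault on the data to the start of the stage if it precedes the addition in (4), and to the end otherwise. In both cases it is conjugated through an initial segment of (1)--(3). This is a CNOT circuit, so the $X$-part and the $Z$-part can be treated separately.

A fault during (1) gives a local error of each type, by the definition of $\Gamma$. A fault during (2), or on a qudit not used in (3), is equivalent to some error on one qudit at the end of (1). It too gives a local error of each type.

During (3) and (4), each listed qudit holds a partial sum $\sum_{i\in I}a_{j,i}x^{(j)}_i$ over an interval $I$. A $Z$-error on it is therefore a $Z$-hook. The value that a qudit had before (3) is its current value plus the current values of the qudits that have been added into it. Each qudit is added into at most one other. An $X$-error thus changes at most two of the values before (3), which gives two local errors.

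An $X$-error on the ancilla misreports one symbol. A $Z$-error on it either has no effect or applies a multiple of the full check, which is a hook. Conjugating by Hadamard gates gives the statement for $X$-checks.
\end{proof}

\subsection{Choosing the checks}
We describe the treatment of $X$-errors; that of $Z$-errors is symmetric. The two halves of the $Z$-checks are measured at different times. They see errors $x$ and $x+d$, where $d$ is a sum of local errors by Lemma~\ref{lem:faults}. Accordingly, put
\[
\Phi_j(x,d)=\begin{cases}x^{(j)}&\text{if }j\le\ell,\\(x+d)^{(j)}&\text{if }j>\ell.\end{cases}
\]
Call $d$ \emph{short} if it is a sum of at most $4t$ local errors. There are at most $q^{8t}$ short vectors. The errors that we allow to survive a correction form the set
\[
\cR=\big\{x:\text{ for some short }d,\ \Phi_j(x,d)\ne0\text{ for at most }\ell/10\text{ indices }j\big\}.
\]
This set contains $0$ and does not depend on $A$ or $B$.

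\begin{lemma}\label{lem:residual}
We have $|\cR|\le q^{8t+2}$, and each element of $\cR$ is supported on at most $4t$ cells.
\end{lemma}

\begin{proof}
Fix $d$ and the set $J$ of indices with $\Phi_j(x,d)\ne0$. The difference of two solutions $x$ has zero slices outside $J$, so it vanishes by \eqref{eq:spread}. There are at most $q^{8t}$ choices for $d$ and $2^{2\ell}=q^2$ for $J$.

If $d_i=0$, then $g_j\cdot x_i=0$ for all $j\notin J$. Hence $x_i=0$, again by \eqref{eq:spread}.
\end{proof}

Let $\cX$ be the set of sums of one element of $\cR$ and at most $4t$ local errors or $X$-hooks. It depends on $B$ but not on $A$, and $|\cX|\le q^{16t+2}$.

\begin{lemma}\label{lem:choice}
There is a choice of $A,B$ for which the following holds, together with its counterpart for $Z$-errors. Let $x\in\cX+\cX$ and let $d$ be short. If $a_j\cdot\Phi_j(x,d)\ne0$ for at most $2t$ indices $j$, then $x\in\cR+\cS$. If in addition $d=0$, then $x\in\cS$.
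\end{lemma}

\begin{proof}
Choose $(A,B)$ uniformly among all pairs of independent, mutually orthogonal tuples. This distribution is symmetric in $A$ and $B$. It is therefore enough to show that the statement for $X$-errors fails with probability less than $1/2$.

The marginal law of $B$ is that of $2\ell$ independent uniform vectors, conditioned on linear independence. Given $B$, the law of $A$ is that of $2\ell$ independent uniform vectors in $B^\perp$, conditioned in the same way. Each conditioning event has probability at least $1/2$.

Except with probability at most $2nq^{2\ell-n/\ell}\le2nq^{-2\ell}$, the tuple $B$ has the following property:
\begin{equation}\label{eq:interval}
\text{no nonzero vector of }\operatorname{span}B\text{ vanishes on an interval of length }\ge n/\ell .
\end{equation}
Fix such a $B$, and fix $x$ and $d$.

By Lemma~\ref{lem:residual}, there are at most $20t$ exceptional cells outside which $d$ vanishes and $x$ is a sum of at most $8t$ hooks. The exceptional cells and the endpoints of the hooks cut $[n]$ into at most $36t+1$ intervals. One of these, $I$, has length at least $(n-20t)/(36t+1)\ge n/\ell$. On $I$, each hook either vanishes or agrees with a multiple of an $X$-check. So there is $s\in\cS$ such that $y=x+s$ and $d$ both vanish on $I$. The vector $s$ has zero syndrome, whence
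\[
a_j\cdot\Phi_j(x,d)=a_j\cdot\Phi_j(y,d)\qquad\text{for all }j.
\]

Suppose first that at most $\ell/10$ of the vectors $\Phi_j(y,d)$ are nonzero. Then $y\in\cR$, and if $d=0$ then $y=0$ by \eqref{eq:spread}. The conclusion holds for this pair $(x,d)$, whatever $A$ is.

Suppose now that more than $\ell/10$ of them are nonzero. They vanish on $I$, so by \eqref{eq:interval} they lie outside $\operatorname{span}B=(B^\perp)^\perp$. For independent uniform $a_j\in B^\perp$, the corresponding products $a_j\cdot\Phi_j(y,d)$ are independent and uniform in $\F_q$. At most $2t$ of them are nonzero with probability at most $2^{2\ell}q^{2t-\ell/10}$.

There are at most $q^{40t+4}$ pairs $(x,d)$. The total failure probability is thus at most
\[
2nq^{-2\ell}+2q^{42t+6-\ell/10}=2nq^{-2\ell}+2q^{6-2\ell/125},
\]
which is less than $1/2$ for large $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inner}]
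In each round, the controller looks for $\hat x\in\cX$ and a sum $\hat d$ of at most $2t$ local errors such that the symbols $a_j\cdot\Phi_j(\hat x,\hat d)$ agree with the reported ones in all but $t$ places. It applies $X^{\hat x}$ at the end of the round, or does nothing if no such pair exists. It treats $Z$-errors in the same way.

Let $x$ be the $X$-error at the ideal measurement of the first stage, in the description of Lemma~\ref{lem:faults}. We show by induction on the round that $x\in\cX+\cS$. This is clear in the first round.

Suppose that it holds in some round. The second stage sees $x+d$, where $d$ is a sum of at most $2t$ local errors, and at most $t$ symbols are misreported. Up to an element of $\cS$, the pair $(x,d)$ is therefore a valid choice for the controller. For the pair it does choose, $d+\hat d$ is short, and $a_j\cdot\Phi_j(x+\hat x,d+\hat d)\ne0$ for at most $2t$ indices. Lemma~\ref{lem:choice} gives $x+\hat x\in\cR+\cS$.

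At most $2t$ further faults contribute before the same point of the next round. They add at most $4t$ local errors or $X$-hooks, which completes the induction.

For the same reason, the final $X$-error lies in $\cX+\cS$. The decoder returns an element of $\cX$ with the given exact syndrome, or any vector with that syndrome if there is none. Its answer is correct modulo $\cS$, by the case $d=0$ of Lemma~\ref{lem:choice}. The argument for $Z$-errors is identical.
\end{proof}

\section{Fault Tolerance with Optimal Redundancy}

We now prove Theorem~\ref{thm:upper}.

\subsection{The blocks}
A \emph{level-$1$ block} is a block of the code of Proposition~\ref{prop:inner}, with
\begin{equation}\label{eq:parameters}
t=\lceil16(\kappa+1)L\rceil,\qquad \ell=500t,\qquad n=\lfloor c_1/(p\ell^2)\rfloor .
\end{equation}
The absolute constants $\kappa\ge1$ and $c_1\le1$ are fixed below. For small $p$ we have $4\ell^2\le n\le q^{1/3}$. The length $n_1=n\ell^2$ satisfies $c_1/(2p)\le n_1\le1/p$.

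For $j\ge2$, let $m_j$ be the least integer of the form $2^u-1$ with $m_j\ge n_{j-1}^2$, and put $t_j=\lfloor m_j^{1/4}\rfloor$. A \emph{level-$j$ block} consists of $m_j$ blocks of level $j-1$. For each logical index, the $m_j$ logical qubits with that index are encoded in the quantum BCH code that corrects $t_j$ errors. This code has rate at least $1-m_j^{-1/2}\ge1-1/n_{j-1}$. The length $n_j=m_jn_{j-1}$ of the block satisfies
\begin{equation}\label{eq:growth}
n_{j-1}^3\le n_j\le n_{j-1}^4,\qquad t_j\ge n_j^{1/8}/2 .
\end{equation}
Given an exact syndrome, we decode a level-$j$ block by first decoding its sub-blocks and then the BCH codes.

Let $J\ge2$ be the least level with $n_J\ge\log^{16}(kT/\delta)$. Then $n_J\le(p^{-1}\log(kT/\delta))^{O(1)}$. We store the $k$ qubits in as few level-$J$ blocks as possible.

\subsection{The schedule}
Every level-$1$ block runs rounds continually and in step with the others. We reserve $O(1)$ steps at the end of each round for a possible refresh.

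The states needed at level $j$ have at most $4n_j$ qubits, and they are prepared by $n_j^{O(1)}$ gates. Since $L\le n_j$, Theorem~\ref{thm:prep} gives an absolute constant $\kappa$ such that a factory for any of them uses at most $n_j^\kappa$ qubits and steps. This is the constant in \eqref{eq:parameters}.

For $2\le j\le J$, each level-$j$ factory serves up to $n_j^{\kappa+1}$ blocks in turn. It is started so that its output arrives exactly when needed. Each level-$j$ block is thereby refreshed at least once in every
\[
\tau_j=n_j^{2\kappa+1}
\]
rounds. After a refresh, the measured qubits are handed back to the factory. A refresh of a block counts as a refresh of all its sub-blocks, and replaces any of theirs that is due in the same round.

For a computation we double the number of level-$J$ factories. The additional ones first prepare the blocks in the logical all-zero state, and then perform the gates. To apply a gate $U$ within one or two blocks, we refresh these blocks with resource states whose output halves have been acted on by the logical $U$. For a Clifford gate the byproduct is a Pauli operator. For a $\pi/8$ gate it is a Clifford operator, which a second such refresh removes. We always perform the second refresh, so that the timing does not depend on measurement outcomes. These refreshes also replace any periodic ones due in the same round.

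A layer of the simulated circuit has at most $n_J$ gates on each block. It splits greedily into $2n_J$ batches in which no block occurs twice, and each batch takes $n_J^{O(1)}$ steps. At the end we measure all data qubits and decode the outcome classically. The computation takes $Tn_J^{O(1)}$ steps.

\subsection{Space}
Let $N_0$ be the number of data qubits. Since $\sum_j1/n_j=O(p)$, the rates of the codes give
\[
N_0\le\big(1+O(1/n)+O(p)\big)k+n_J .
\]
The ancillas of the rounds number $N_0/n$. There are $N_0/n_j$ blocks of level $j$, so their factories occupy at most $2(N_0/n_j^2+n_j^\kappa)$ qubits. As $1/n=O(pL^2)$, the total is
\[
N\le\big(1+O(pL^2)\big)k+n_J^{O(1)} .
\]

\subsection{Errors}
We treat each output qubit of a factory as one more site. The sites of the measured half of a resource state, and those of the Bell measurement, are assigned to the round that ends. The sites of the other half are assigned to the round that begins. Each round of a level-$1$ block then has at most $C_0n\ell^3$ sites, for an absolute constant $C_0$.

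A factory has its own independent noise, and its target state is chosen before it starts. Conditioning on the faults outside the factories, and then on the factory runs in the order in which they start, we obtain
\begin{equation}\label{eq:local}
\Pr[\text{all sites of }W\text{ are faulty}]\le(p')^{|W|}\qquad\text{for every set of sites }W.
\end{equation}

An \emph{epoch} of a block is an interval between consecutive refreshes of it, where the creation and the final decoding of the block also count as refreshes. An epoch lasts at most $\tau_j$ rounds at level $j\ge2$, and at most $\tau_2$ rounds at level $1$. Distinct epochs of the same level have disjoint sets of sites.

A level-$1$ epoch is \emph{bad} if one of its rounds has more than $t$ faults. A level-$j$ epoch is bad if it contains more than $t_j$ bad epochs of level $j-1$. All other epochs are \emph{good}.

\begin{lemma}\label{lem:good}
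If all faults are Pauli operators, a good epoch causes no logical error on its block.
\end{lemma}

\begin{proof}
At level $1$ this is Proposition~\ref{prop:inner}, because a refresh applies the decoder to an exact syndrome.

Let $j\ge2$. Each epoch of a sub-block, good or bad, ends by returning that sub-block to its code space with some logical Pauli error. This error affects none of the later syndromes of the sub-block. Over the level-$j$ epoch, the logical error of a sub-block is thus the product of the logical errors of its own epochs. By induction it is trivial for all but $t_j$ sub-blocks. Each BCH code therefore sees at most $t_j$ errors and corrects them.
\end{proof}

Being good depends only on the set of faulty sites. An arbitrary error from a factory is a linear combination of Pauli errors on the faulty sites, so by linearity the lemma covers it too. The memory and the computation are thus exact whenever all level-$J$ epochs are good.

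\begin{lemma}\label{lem:bad}
For $j\ge2$, a given level-$j$ epoch is bad with probability at most $2^{-t_j}$.
\end{lemma}

\begin{proof}
A \emph{witness} for a level-$1$ epoch is a set of $t+1$ sites in one of its rounds. A witness for a level-$j$ epoch is a union of witnesses for $t_j+1$ distinct epochs of level $j-1$ inside it. Every bad epoch has a witness all of whose sites are faulty. Let $\varepsilon_j$ be the largest value, over level-$j$ epochs, of $\sum_W(p')^{|W|}$, where $W$ ranges over the witnesses. By \eqref{eq:local} it suffices to bound $\varepsilon_j$.

Choose $c_1$ so that $2eC_0n\ell^3p'\le t$. This is possible with an absolute $c_1$, since $t=\ell/500$ and $n\ell^2p\le c_1$. Then
\[
\varepsilon_1\le\tau_2\Big(\frac{eC_0n\ell^3p'}{t+1}\Big)^{t+1}\le n_2^{2\kappa+1}2^{-t}\le n_2^{-2\kappa-3},
\]
where the last step uses $n_2\le p^{-4}$ and \eqref{eq:parameters}.

Suppose that $\varepsilon_{j-1}\le n_j^{-2\kappa-3}$. A level-$j$ epoch contains at most $m_j\tau_j\le n_j^{2\kappa+2}$ epochs of level $j-1$, and their sites are disjoint. Hence
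\[
\varepsilon_j\le(m_j\tau_j\varepsilon_{j-1})^{t_j+1}\le2^{-t_j}.
\]
By \eqref{eq:growth}, this is at most $n_{j+1}^{-2\kappa-3}$ once $n_1$ is large enough, that is, once $p$ is small enough. The induction continues.
\end{proof}

There are at most $kTn_J^{O(1)}$ epochs of level $J$. By Lemma~\ref{lem:bad} and \eqref{eq:growth}, the probability that one of them is bad is at most
\[
kT\,n_J^{O(1)}\,2^{-n_J^{1/8}/2}\le\delta ,
\]
because $n_J^{1/16}\ge\log(kT/\delta)$ and $n_J$ is large. This proves Theorem~\ref{thm:upper}. \qed

\begin{comm}
The constants in our two bounds are far apart, and the threshold $p_0$ is very small. The construction needs unrestricted connectivity. Its level-$1$ decoder searches a table of size $2^{O(\log^2(1/p))}$, which is independent of $k$ but not polynomial in $1/p$. We leave open the leading constant in $1-M(p)$, and the corresponding law for the erasure noise studied in \cite{PSZ26}.
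\end{comm}

\end{document}
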